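\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fB}{\mathfrak B(\alpha)}
\newcommand{\bth}{\boldsymbol\theta}
\newcommand{\bu}{\mathbf u}
\newcommand{\MI}{\mathcal I}

\title[Restriction estimates for curves and general measures]{The range of restriction estimates for curves with respect to general measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $L^p$--$L^q$ adjoint restriction estimates for nondegenerate curves in $\R^d$ with respect to arbitrary $\alpha$-dimensional measures. For $d\ge3$ and every $\alpha$ we determine the range of exponents up to its boundary, and for $\alpha\neq1/d$ we also prove the estimates on the end line. In the plane the corresponding statement is false for $1/2<\alpha<2$. For $1/2<\alpha\le1$ we show that the correct threshold there is $q=6\alpha/(1+\alpha)$. The proofs in dimensions two and three combine the Furstenberg set estimate of Ren and Wang with Mann's theorem on the density of sumsets.
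\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and let $\gamma:I=[0,1]\to\R^d$ be a $C^{d+1}$ curve with
\begin{equation}\label{torsion}
\det(\gamma'(t),\dots,\gamma^{(d)}(t))\ne0,\qquad t\in I.
\end{equation}
For $\lambda\ge1$ put $T_\lambda^\gamma f(x)=\int_Ie^{i\lambda x\cdot\gamma(t)}f(t)\,dt$. For $0<\alpha\le d$ let $\fB$ be the set of positive Borel measures with $\mu(B(x,r))\le r^\alpha$ for all $x$ and $r$. We ask for which $1\le p,q\le\infty$ the estimate
\begin{equation}\label{frac}
\|T_\lambda^\gamma f\|_{L^q(d\mu)}\le C\lambda^{-\alpha/q}\|f\|_{L^p(I)}
\end{equation}
holds with $C$ independent of $\lambda$, $f$ and $\mu\in\fB$.

\subsection*{\it Nondegenerate curves}
For Lebesgue measure the sharp estimates are due to Zygmund \cite{Z} and Drury \cite{D}. For general measures, Ham and Lee \cite{HL} introduced the exponent
\[
\beta=(j+1)\alpha+\tfrac12(d-j-1)(d-j),\qquad d-j-1<\alpha\le d-j,
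\]
and proved \eqref{frac} under the conditions
\[
\beta/q+1/p<1,\quad q>\beta+1,\quad d/q+1/p\le1,\quad q\ge2d.
\]
See \cite{HKL} for sharpness on spheres. The last two conditions come from a $d$-linear Plancherel estimate, and they restrict the range whenever $\alpha<2$. The end line $\beta/q+1/p=1$ was left open in \cite{HL}, where it was thought unlikely to hold for general measures.

We set $\beta_*=\max(\beta,1)$, so that $\beta_*=\beta$ exactly when $\alpha\ge1/d$.

\begin{theorem}\label{main}
Let $\gamma\in C^{d+1}(I)$ satisfy \eqref{torsion} and let $0<\alpha\le d$.

\textup{(i)} Suppose that $d\ge3$, or that $d=2$ and $\alpha\notin(1/2,2)$. Then \eqref{frac} holds if
\[
\beta_*/q+1/p\le1,\qquad q>\beta_*+1,
\]
where for $\alpha=1/d$ the first inequality is required to be strict.

\textup{(ii)} For all $d$ and $\alpha$, \eqref{frac} fails if $\beta_*/q+1/p>1$ or $q<\beta_*+1$.

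\textup{(iii)} Let $q=\beta_*+1$ and $\beta_*/q+1/p\le1$. Then \eqref{frac} holds if $\alpha<1/d$ and fails if $\alpha\ge2$.
\end{theorem}

Thus the set of admissible $(p,q)$ is known exactly when $\alpha\ge2$ or $\alpha<1/d$, and up to its boundary for every $\alpha$ when $d\ge3$. Sufficiency for $\alpha\le1/d$ is the classical $TT^*$ argument (cf.\ \cite{S}).

\subsection*{\it Plane curves}
The cases excluded from (i) are true exceptions. Set
\[
q_\alpha=\frac{6\alpha}{1+\alpha}\quad(1/2<\alpha\le1),\qquad q_\alpha=\alpha(4-\alpha)\quad(1<\alpha<2).
\]

\begin{theorem}\label{plane}
Let $d=2$, $1/2<\alpha<2$, and let $\gamma\in C^3(I)$ satisfy \eqref{torsion}. Then \eqref{frac} holds if $\beta/q+1/p\le1$ and $q>q_\alpha$. For the parabola, \eqref{frac} fails for every $p$ if $q<6\alpha/(1+\alpha)$.
\end{theorem}

Note that $6\alpha/(1+\alpha)>\beta+1$ here unless $\alpha=1$. The theorem is sharp for $\alpha\le1$, apart from the value $q=q_\alpha$. For $\alpha=1$ it gives $L^q\to L^q(d\mu)$ bounds for all $q>3$. The closest earlier results are the local broad $L^2$ estimates of Wu \cite{W} and of Zhao and Zhao \cite{ZZ}, whose exponents correspond to $q=18/5$ and $q=31/9$. The exponent conjectured in \cite{ZZ} corresponds to $q=3$; our notion of broadness differs from theirs. Other values of $\alpha$ are studied in \cite{CGL,CGLW}.

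Three questions remain open. For $d=2$ and $1<\alpha<2$ there is a gap between $6\alpha/(1+\alpha)$ and $\alpha(4-\alpha)$. We do not decide the critical value of $q$ when $1/d\le\alpha<2$. Nor do we decide the end line when $\alpha=1/d$.

\subsection*{\it Method}
As in \cite{HL}, we use the broad--narrow idea of Bourgain and Guth \cite{BG}, but we replace the $d$-linear estimate by a stronger estimate at broad points. The end line then follows from a Whitney summation of the kind used in \cite{TVV}. For $d\ge4$, and for $d=3$ with $\alpha\le1$, the broad estimate comes from a count of tangencies in the spirit of Kolasa and Wolff \cite{KW}.

The remaining cases use the theorem of Ren and Wang \cite{RW}. Furstenberg estimates were applied to weighted restriction by Wu \cite{W}, and our limiting branching functions follow ideas in \cite{CPZ,OS}. The new point is that the Furstenberg estimate becomes a sumset condition on the set of scales, to which Mann's theorem \cite{M} applies.

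Section 2 deduces the positive results from the broad estimate, which is proved in Sections 3 and 4. Appendix A contains the examples, and Appendix B a version of Mann's theorem for functions.

\section{Proof of Theorems \ref{main} and \ref{plane}}

\subsection*{\it Normalization of curves and measures}
Since $\fB$ is invariant under $\mu\mapsto\lambda^\alpha\mu(\cdot/\lambda)$, we take $\lambda=1$ and write $T=T_1^\gamma$. For $\theta=[t_\theta,t_\theta+\delta]\subset I$ put $f_\theta=f\chi_\theta$ and
\[
L_\theta=(\delta\gamma'(t_\theta),\dots,\delta^d\gamma^{(d)}(t_\theta)),\qquad
\gamma_\theta(s)=L_\theta^{-1}(\gamma(t_\theta+\delta s)-\gamma(t_\theta)).
\]
Let $\mathfrak G$ be the class of curves $\gamma$ such that $\gamma$ and all $\gamma_\theta$ lie in a fixed small $C^{d+1}$ neighborhood of $(t,\dots,t^d/d!)$. It is closed under $\gamma\mapsto\gamma_\theta$.

By \cite[Lemmas 2.1 and 2.3]{HL}, $\gamma_\theta\in\mathfrak G$ if $\gamma$ satisfies \eqref{torsion} and $\theta$ is short, and the image of $\mu\in\fB$ under $L_\theta^t$ lies in $C\delta^{-\beta}\fB$. So we assume $\gamma\in\mathfrak G$, and all constants will be uniform over this class. If $t_1,\dots,t_n$ are $\delta$-separated and $m_1+\dots+m_n=d$, then divided differences show that
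\begin{equation}\label{hermite}
|\det(\gamma^{(k)}(t_i))_{i\le n,\,1\le k\le m_i}|\gtrsim\delta^{d^2}.
\end{equation}
We write $P(t,\delta)=\{z:|z\cdot\gamma^{(k)}(t)|\le\delta^{-k},\ 1\le k\le d\}$.

\begin{lemma}\label{kernel}
Let $\tau\subset I$ be an interval, $\|\psi\|_\infty+\|\psi'\|_1\le1$ and $0<\delta\le1$. If $z\notin P(t,\delta)$ for all $t\in\tau$, then $|\int_\tau e^{iz\cdot\gamma}\psi|\lesssim\delta$. In particular the integral is always $O((1+|z|)^{-1/d})$.
\end{lemma}

\begin{proof}
After splitting $\tau$ we may assume that $|z\cdot\gamma^{(k)}|\gtrsim|z|$ on $\tau$ for one $k$. If $|z|\gtrsim\delta^{-k}$, apply van der Corput's lemma, or integrate by parts if $k=1$. Otherwise at each point $|z\cdot\gamma^{(m)}|>\delta^{-m}$ for some $m<k$. By Rolle's theorem these functions have $O(1)$ intervals of monotonicity, so van der Corput's lemma applies on $O(1)$ subintervals.
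\end{proof}

Let $\alpha\le1/d$. By Lemma \ref{kernel} the kernel of $TT^*$ lies in $L^{q/2}(d\mu)$, uniformly in the other variable, if $q>2d\alpha$. Young's inequality gives $T:L^2\to L^q(d\mu)$ when also $q\ge2$. Interpolation with the $L^1\to L^\infty$ bound and H\"older's inequality prove the positive assertions for these $\alpha$. From now on $\alpha>1/d$.

\subsection*{\it Broad points}
Put $\|\psi\|_\theta^2=|\theta|^{-1}\|\psi\|_{L^2(\theta)}^2+|\theta|\|\psi'\|_{L^2(\theta)}^2$ and
\[
M_\theta f(x)=\sup_{\|\psi\|_\theta\le1}\Big|\int_\theta e^{ix\cdot\gamma}f\psi\Big|.
\]
Admissible $\psi$ have bounded supremum and variation. Hence:
\begin{itemize}
\item $|Tf_\theta|\le M_\theta f\le|\theta|^{1/2}\|f_\theta\|_2$;
\item $M_\theta f\lesssim\sum M_{\theta'}f$ for any partition of $\theta$ into intervals $\theta'$;
\item $M_\theta f(x+z)\sim M_\theta f(x)$ if $|z\cdot\gamma'|\lesssim|\theta|^{-1}$ on $\theta$.
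\end{itemize}
If $Y$ is finite and $\psi_x$ is extremal at $x$, Schur's test gives
\begin{equation}\label{tt}
\sum_{x\in Y}M_\theta f(x)^2\le\|f_\theta\|_2^2\max_{x\in Y}\sum_{y\in Y}\Big|\int_\theta e^{i(x-y)\cdot\gamma}\psi_x\overline{\psi_y}\Big|.
\end{equation}

Fix $0<\epsilon<1/2$. We call $x$ \emph{broad} if $M_\theta f(x)\le|\theta|^\epsilon M_If(x)$ for all dyadic $\theta$. Let $\mathcal Bf$ equal $M_If$ at broad points and $0$ elsewhere. At a broad point, $\gtrsim\delta^{-\epsilon}$ dyadic intervals $\tau$ of length $\delta$ satisfy
\begin{equation}\label{many}
M_\tau f(x)\gtrsim\delta M_If(x).
\end{equation}
Put $q_0=q_\alpha$ if $d=2$ and $\alpha<2$, and $q_0=\beta+1$ otherwise. Then $2<\beta+1\le q_0<2\beta$.

\begin{proposition}\label{broad}
If $q>q_0$ and $\mu\in\fB$, then $\|\mathcal Bf\|_{L^q(d\mu)}\lesssim_{\epsilon,q}\|f\|_2$.
\end{proposition}

For $\alpha\ge2$ we have $q_0\ge2d$, and we can use \cite[Proposition 2.6]{HL}. It states that $\|\prod_{i=1}^dTf_i\|_{L^2(d\mu)}\lesssim_\delta\prod\|f_i\|_2$ when the $f_i$ are supported in $\delta$-separated intervals. Expanding $\psi$ in the cosine basis $e_k$ of $\tau$, with $|e_k|\le\sqrt2$, we get
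\[
(M_\tau f)^2=\sum_{k\ge0}(1+\pi^2k^2)^{-1}|T(f_\tau e_k)|^2.
\]
So the same estimate holds for $\prod M_{\tau_i}f$, and \eqref{many} proves the proposition.

For $\alpha<2$ we discretize. Call a finite set an \emph{$\alpha$-set} if it has at most $\ell^\alpha$ points in each dyadic cube of side $\ell\ge1$. If $X$ is a maximal $\alpha$-set in a bounded set $G$, then $G$ is covered by disjoint dyadic cubes which each contain at least $\ell^\alpha/2$ points of $X$. So $\mu(G)\lesssim\#X$. It therefore suffices to show, for every $q>q_0$, that
\begin{equation}\label{discrete}
\#X\lesssim h^{-q}
\end{equation}
whenever $\|f\|_2\le1$ and $X$ is an $\alpha$-set of broad points on which $h\le M_If\le2h$. This is done in Sections 3 and 4.

\subsection*{\it Summation over scales}
In the rest of this section $q_0<q<2\beta$, and $\|\cdot\|_q$ is the norm of $L^q(d\mu)$.

\begin{lemma}\label{loss}
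Let $|f|\le\chi_F$ and $|F|\le\nu\le1$. Then $\|Tf\|_q^q\lesssim_{\epsilon'}\nu^{q-\beta-\epsilon'}$ for every $\epsilon'>0$. Suppose also that $0<\kappa<1$ and $|F\cap\theta|\le\nu^{1+\kappa}$ for all dyadic $\theta$ of some length $\delta_1\sim\nu^{1-\kappa}$. Then $\|Tf\|_q^q\lesssim\nu^{q-\beta+c}$ with $c=c(\kappa,q)>0$.
\end{lemma}

\begin{proof}
Given $x$, choose a dyadic $\theta$ which maximizes $|\theta|^{-\epsilon}M_\theta f(x)$. The maximum is at least $|Tf(x)|$, and $x$ becomes a broad point when $\theta$ is rescaled to $I$. So Proposition \ref{broad} gives
\[
\|Tf\|_q^q\lesssim\sum_\theta|\theta|^{q/2-\beta-\epsilon q}\|f_\theta\|_2^q
\le\sum_{\delta\text{ dyadic}}\delta^{q/2-\beta-\epsilon q}\,\nu\min(\delta,\nu)^{q/2-1}.
\]
For small $\epsilon$ this is $O(\nu^{q-\beta-\epsilon q})$. Under the second hypothesis, $\min(\delta,\nu)$ may be replaced by $\min(\delta,\nu^{1+\kappa})$ for $\delta\le\delta_1$. These terms gain a factor $\nu^{\kappa(q-\beta-1-\epsilon q)}$, and the terms $\delta>\delta_1$ gain $\nu^{\kappa(\beta-q/2)}$.
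\end{proof}

\begin{lemma}\label{bilinear}
Let $f_1,f_2$ be supported in intervals at distance at least $1/4$, with $|f_i|\le\chi_F$ and $|F|\le\nu\le1$. Then $\|\min_i|Tf_i|\|_q^q\lesssim\nu^{q-\beta+c}$ for some $c>0$.
\end{lemma}

\begin{proof}
Let $\kappa$ and $\nu$ be small and let $\delta_1\sim\nu^{1-\kappa}$ be dyadic. At most $\nu^{-\kappa}$ dyadic intervals of length $\delta_1$ have $|F\cap\theta|>\nu^{1+\kappa}$. By the second part of Lemma \ref{loss} we may assume that $f_1,f_2$ are supported in these. On the set where $\min|Tf_i|\le\nu^{1+\kappa}$, the first part of that lemma with a smaller exponent in $(q_0,q)$ gives the claim.

At any other point, $|T(f_i)_{\theta_i}|\ge\nu^{1+2\kappa}$ for one of these intervals $\theta_i$, for $i=1,2$. Rescale $\theta_i$ to $I$. The rescaled function is Lipschitz, and it is bounded in some $L^r(dx)$ by Lemma \ref{loss} with $\alpha=d$. So the set where it is $\gtrsim\nu^{3\kappa}$ is covered by $\nu^{-O(\kappa)}$ unit balls. These correspond to translates of $P(t_{\theta_i},\delta_1)$.

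By \eqref{hermite}, the intersection of two such translates for $i=1,2$ lies in a box with sides $O(\delta_1^{-\min(k,d-1)})$, $1\le k\le d$. Cover it by cubes of side $\delta_1^{-\min(j+1,d-1)}$, with $j$ as in the definition of $\beta$. Its measure is then seen to be $O(\delta_1^{-\beta+\min(1,\alpha)})$. Since $|Tf_i|\le\nu$, these points contribute at most $\nu^{q-\beta+\min(1,\alpha)-O(\kappa)}$.
\end{proof}

\subsection*{\it The end line}
Fix $x$ and divide $I$ into four equal intervals. Discard the end interval for which $|Tf_\theta(x)|$ is smaller, and do so again with the remaining three. Halve the two survivors and repeat. This gives
\[
|Tf(x)|\le2\sum_{\delta\text{ dyadic}}\max_{\theta,\theta'}\min(|Tf_\theta(x)|,|Tf_{\theta'}(x)|),
\]
where $\theta,\theta'$ are dyadic of length $\delta$ and at distance $\delta$ or $2\delta$.

Let $|f|\le\chi_F$ and $|F|=\nu$. Rescale the convex hull $\theta^*$ of each pair and apply Lemma \ref{bilinear}. We obtain
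\begin{align*}
\|Tf\|_q&\lesssim\sum_\delta\Big(\sum_{\theta^*}\delta^{-c}|F\cap\theta^*|^{q-\beta+c}\Big)^{1/q}\\
&\lesssim\sum_\delta\big(\delta^{-c}\nu\min(\delta,\nu)^{q-\beta-1+c}\big)^{1/q}\lesssim\nu^{1-\beta/q}.
\end{align*}
This is the restricted type estimate on the line $\beta/q+1/p=1$ for $q_0<q<2\beta$. Since $p<q$ there, Marcinkiewicz interpolation with the $L^1\to L^\infty$ bound gives the strong estimate on the line for all $q>q_0$. H\"older's inequality gives the larger values of $p$. This proves the positive assertions of both theorems.

\section{Proof of Proposition \ref{broad}; counting tangencies}

In this section $d\ge4$ and $\alpha<2$, or $d=3$ and $\alpha\le1$. Let $N=\#X$ be large and let $R=CN^d$. Fix large integers $J$ and $n\ge J^2$, and put $\eta=1/n$ and $K=R^\eta$. Here and in Section 4, $\log$ is taken to base $R$, and lengths are tacitly rounded to powers of $2$.

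\subsection*{\it Refinement of $X$}
By \eqref{many} and pigeonholing, we can pass to a subset with $\gtrsim K^{-J}N$ points on which $M_{\tau_j}f\gtrsim h/K$ for $1\le j\le J$. Here the $\tau_j$ are fixed intervals of length $1/K$ at mutual distance $\gtrsim_J1$. Losing a power of $\ln R$, we may also assume that for $w\in\eta\Z\cap[0,1)$ every occupied dyadic cube of side $R^{w+\eta}$ has $\sim b_w$ occupied \emph{children} of side $R^w$. Put $\varphi(w)=\sum_{w'<w}\log b_{w'}$. Then $\varphi(w)\le\min(\alpha w,\log N)+O(\eta)$.

For $1\le m\le d-2$ let $n_m=\lceil d/m\rceil$, so that $1/n_m\ge m/(2d-3)$. Group the children of a cube according to the dyadic cube of side $R^w$ in $\R^m$ which contains $(z\cdot\gamma^{(k)}(t_{\tau_j}))_{k\le m}$, where $z$ is the center of the child. We call the groups \emph{$(j,m)$-slabs}. A slab is \emph{heavy} if it has more than $b_w^{1-1/n_m}\ln R$ members.

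For each $j$ there are $O(b_w^{1/n_m}/\ln R)$ heavy $(j,m)$-slabs. By \eqref{hermite}, $n_m$ of these slabs with distinct $j$ have $O(1)$ members in common. So only $O(b_w/\ln R)$ children lie in $d$ heavy slabs with the same $m$.

Hence, for half of the points and at every scale $w$, fewer than $d^2$ indices $j$ give a heavy slab containing the point. For each such point some $j$ does so at no more than $d^2n/J$ scales. Pigeonholing $j$ and this set of \emph{exceptional} scales, we obtain $Y\subset X$ with $\#Y\gtrsim R^{-O(1/J)}N$.

\subsection*{\it The count}
Fix $x\in Y$, $\delta=R^{-a}\in[1/N,1]$ and $0\le l\le da$. Let $D$ be the number of $y\in Y$ with $1+|y-x|\sim R^l$ and $y-x\in P(t,\delta)$ for some $t\in\tau_j$. By \eqref{tt} and Lemma \ref{kernel},
\begin{equation}\label{schur}
Nh^2\lesssim R^{O(1/J)}\max_{x,a,l}R^{-a}D.
\end{equation}
For $1\le m\le d-2$ with $(m+1)a\le l$, put
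\[
w_m=(m+1)a-\frac{l-(m+1)a}{d-m-1}\ge ma.
\]

\begin{lemma}\label{slabs}
Let $w\ge w_m$. In any cube of side $R^{w+\eta}$, the children containing points counted by $D$ lie in $O(1)$ of the $(j,m)$-slabs.
\end{lemma}

\begin{proof}
Put $\rho=R^w$ and $A=K\rho+\delta^{-m-1}$. Fix one such point $x+z_0$. Let $x+z$ be another, with $z\in P(t,\delta)$. Then $t$ belongs to
\[
U=\{t\in\tau_j:|z_0\cdot\gamma^{(k)}(t)|\le CA\text{ for }k\le m+1\}.
\]
Since $|z-z_0|\lesssim K\rho$, $|\tau_j|=1/K$ and $\delta^{-m}\le\rho$, we have
\[
(z-z_0)\cdot\gamma^{(k)}(t_{\tau_j})=-z_0\cdot\gamma^{(k)}(t)+O(\rho),\qquad k\le m.
\]
So it suffices to cover $U$ by $O(1)$ intervals on which these $z_0\cdot\gamma^{(k)}$ vary by $O(\rho)$.

We can cover $U$ by $O(1)$ intervals of length $\lesssim\min(K^{-1},(AR^{-l})^{1/(d-m-1)})$ on which their derivatives are $O(A)$. Indeed, if $|z_0|\lesssim A$ we take $\tau_j$ itself. Otherwise $|z_0\cdot\gamma^{(k)}|\gtrsim R^l$ on $\tau_j$ for some $k>m+1$, and we use Rolle's theorem and the usual sublevel set bound. The variation is thus $O(\rho)$ if $A\sim K\rho$, and $O(R^{w_m})$ if $A\sim\delta^{-m-1}$.
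\end{proof}

At a nonexceptional scale these slabs are not heavy. The exceptional scales cost at most $R^{d^3/J}$ in total. Using at each scale the largest available $m$, we get
\[
\log D\le\varphi(l)-\frac1{2d-3}\sum_m(\varphi(l)-\varphi(w_m))+O(1/J).
\]
Write $\varphi(l)=\alpha ay$. Up to the errors above, $y\le l/a\le d$ and $\varphi(w_m)\le\alpha w_m$. Therefore
\[
\log D-a\le\varphi(l)-a(1+\alpha\Gamma(y))+O(1/J),
\]
where
\[
\Gamma(y)=\frac1{2d-3}\sum_{m=1}^{d-2}\frac{d-m}{d-m-1}(y-m-1)_+.
\]
We claim that
\begin{equation}\label{numer}
q_0(1/\alpha+\Gamma(y))\ge2y,\qquad0\le y\le d.
\end{equation}
Then \eqref{schur} gives $Nh^2\lesssim N^{1-2/q_0+O(1/J)}$, which proves \eqref{discrete}.

It suffices to check \eqref{numer} at integers $y=k$. For $k\le2$ it follows from $q_0\ge4\alpha$. For $k\ge3$ we have
\[
\Gamma(k)\ge\frac{(d-1)(k-1)(k-2)}{2(d-2)(2d-3)}\ge g:=\frac{(k-1)(k-2)}{4d-9}.
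\]
Write $q_0=A\alpha+B$, where $(A,B)=(d,1)$ if $\alpha\le1$, and $(A,B)=(d-1,2)$ if $\alpha>1$ (so that $d\ge4$). The left side of \eqref{numer} is at least $(\sqrt A+\sqrt{Bg})^2$, and this is at least $2k$ in each case:
\begin{itemize}
\item if $d\ge k+2$, because $4ABg\ge(k+B-3)^2$;
\item if $d=k+1$, because $4dg\ge(k-1)^2$ (for $B=1$) and $g\ge k/11$ (for $B=2$);
\item if $d=k$, because $g\ge k/5$, and $A\ge3k/4$ when $B=2$.
\end{itemize}

\section{Proof of Proposition \ref{broad}; dimensions two and three}

It remains to treat $d=2$ with $1/2<\alpha<2$, and $d=3$ with $1<\alpha<2$. From now on $J=d-1$.

\subsection*{\it Localization}
Let $X$ be as in \eqref{discrete} and contained in a cube of side $R$. Fix $x_0\in X$ and put $\mathcal E=R\sum_{|\theta|=1/R}M_\theta f(x_0)^2$, where the $\theta$ are dyadic. We shall prove that for every $\epsilon'>0$,
\begin{equation}\label{local}
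\#X\lesssim R^{\epsilon'}(\mathcal E/h^2)^{q_0/2}.
\end{equation}

This implies \eqref{discrete} by a version of Tao's sparse ball argument \cite{T}. Let $N=\#X$, $R_0\sim N$ and $R_{k+1}=R_k^{2d}$ for $k\le1/\kappa$, where $\kappa$ is small. By pigeonholing, for some $R=R_k$ there are $\gtrsim N^{1-2\kappa}$ points of $X$ which lie in cubes of side $R$ at mutual distance at least $R^{2d}$. By \eqref{tt} and Lemma \ref{kernel}, the quantities $\mathcal E$ of these cubes have sum $O(1)$. So $N^{1-2\kappa}\lesssim R^{\epsilon'}h^{-q_0}$, and we take $\epsilon'$ small in terms of $\kappa$.

Suppose that \eqref{local} fails along a sequence. Since $\mathcal E\gtrsim h^2$, we have $R\to\infty$. Passing to a subsequence, we may assume that
\begin{equation}\label{contra}
\log\#X\to F_\infty,\qquad\log(\mathcal E/h^2)\to E_\infty,\qquad F_\infty>\tfrac{q_0}2E_\infty.
\end{equation}
Let $\eta=1/n$ and $K=R^\eta$, where $n\to\infty$ so slowly that factors $(C\ln R)^{C(n)}$ are $R^{o(\eta)}$. The symbol $\lessapprox$ hides such factors. We suppress the corresponding additive errors in logarithms and entropies. Until we pass to the limit, the scale parameters $a,w,l$ lie in $\eta\Z$.

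\subsection*{\it A tree of intervals}
The next lemma is a form of the large sieve, proved by Gallagher's method \cite{G}.

\begin{lemma}\label{sieve}
Divide an interval $\theta$ of length $\delta$ into $K$ equal intervals $\theta'$, and let $\mathcal A$ be a set of them. Suppose that $|x_k-x_*|\lesssim\delta^{-2}$. Suppose also that the numbers $\delta(x_k-x_*)\cdot\gamma'(t_\theta)$ are $O(K)$, with $O(1)$ of them in any unit interval. If $\|\psi_k\|_\theta\le1$, then
\[
\sum_k\Big|\sum_{\theta'\in\mathcal A}\int_{\theta'}e^{ix_k\cdot\gamma}f\psi_k\Big|^2\lesssim K\ln K\sum_{\theta'\in\mathcal A}M_{\theta'}f(x_*)^2.
\]
\end{lemma}

\begin{proof}
Let $\sum|c_k|^2=1$ and $\psi=\sum c_k\psi_ke^{i(x_k-x_*)\cdot\gamma}$. By duality it suffices to show that
\[
\sum_{\theta'}\|\psi\|_{\theta'}^2=K\delta^{-1}\|\psi\|_2^2+K^{-1}\delta\|\psi'\|_2^2\lesssim K\ln K.
\]
Order the points by the given numbers. Integration by parts bounds the inner product of two terms of $\psi$ by $C\delta|c_kc_{k'}|/(1+|k-k'|)$. So $\|\psi\|_2^2\lesssim\delta\ln K$. The same argument, with an extra factor $(K/\delta)^2$, treats the part of $\psi'$ in which the exponentials are differentiated. The other part has squared norm $O(K/\delta)$ by the triangle inequality.
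\end{proof}

We construct sets $\Omega_a$ of pairs $(x,\theta)$ with $|\theta|=R^{-a}$ and $M_\theta f(x)\sim m_a$. We start from $\Omega_0=X\times\{I\}$ and $m_0=h$. Divide $\Omega_a$ into \emph{cells} by fixing $\theta$, the dyadic cube of side $R^{2a}$ containing $x$, and $\lfloor R^{-a-\eta}x\cdot\gamma'(t_\theta)\rfloor$. For each of the $K$ children $\theta'$ of $\theta$, the value $M_{\theta'}f(x)$ is constant on a cell up to a bounded factor. Sort the children into classes by the dyadic size of this value at one point of the cell.

Children of size at most $cm_a/K$ contribute at most half of the integral defining $M_\theta f(x)$. All sizes are $O(h)$ by broadness. So for each pair, one of $O(\ln R)$ classes contributes $\gtrapprox m_a$. Keep the pairs for which the size $m_{a+\eta}$ and the cardinality $\sim r_a$ of this class take the most popular dyadic values. Let $\Omega_{a+\eta}$ consist of the corresponding pairs $(x,\theta')$.

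Let $N_a$ be the largest number of values of $\lfloor R^{-a}x\cdot\gamma'(t_\theta)\rfloor$ among the kept pairs of a cell. The triangle inequality and Lemma \ref{sieve} give
\[
m_a\lessapprox r_am_{a+\eta},\qquad N_am_a^2\lessapprox Kr_am_{a+\eta}^2.
\]
Define $\eta s_a=\log r_a$, $S(a)=\sum_{a'<a}\eta s_{a'}$ and $\eta e_a=\log(Kr_am_{a+\eta}^2/m_a^2)$. Then
\begin{equation}\label{tree}
e_a\ge1-s_a,\qquad\log N_a\le\eta e_a,\qquad S(a)\ge\epsilon a.
\end{equation}
The last inequality holds because $hR^{-S(a)}\lessapprox m_a\lesssim R^{-\epsilon a}h$.

Let $\Omega$ be the set of tuples $(x,\theta^1,\dots,\theta^J)$ with $(x,\theta^j)\in\Omega_1$. Then $\#\Omega\gtrapprox R^{JS(1)}\#X$. If $J=2$ we discard the tuples with $\operatorname{dist}(\theta^1,\theta^2)<1/K$. These are a minority, since $r_0\gtrapprox K^\epsilon$.

The discrete variables used in this section generate $C(n)$ partitions of $\Omega$. Pigeonhole the sizes of their atoms, and then repeatedly delete depleted atoms. We may thus assume that in each partition all atoms have the same size up to $\lessapprox$. We call this property \emph{uniformity}.

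Give $\Omega$ the uniform probability. Let $H$ and $\MI$ denote entropy and mutual information to base $R$. Write $\theta^j_a$ for the ancestor of $\theta^j$ of length $R^{-a}$, and put $\bth_a=(\theta_a^j)_j$. The size of $\Omega$ forces $H(x)=\log\#X$ and
\begin{equation}\label{branch}
H(\theta^j_{a+\eta}\mid x,\theta^j_a)=\eta s_a,
\end{equation}
even if we also condition on the other interval. At most $C\mathcal E/(Rm_1^2)$ intervals occur in $\Omega_1$, and $\sum\eta e_a=S(1)+\log(Rm_1^2/h^2)$. Hence
\begin{equation}\label{budget}
\sum_{a<1}\eta e_a+\frac1J\MI(x;\bth_1)\le\log(\mathcal E/h^2).
\end{equation}

\subsection*{\it The branching function}
Let $Q_l$ be the dyadic cube of side $R^l$ containing $x$; for $l\ge1$ it is the whole cube. For $w\le l\le2w$ and $w\le1$ put
\[
u^j_{w,l}=\lfloor R^{-w}x\cdot\gamma'(t_{\theta^j_{l-w}})\rfloor,\qquad B_{w,l}=(\bth_{l-w},Q_l,\bu_{w,l}).
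\]
Thus $B_{w,l}$ records a tube of width about $R^w$ and length $R^l$ through $x$. By the mean value theorem:
\begin{itemize}
\item[$(*)$] if $w'\ge w$ and $l'\ge l$, then $B_{w,l}$ and $\bth_{l'-w'}$ determine $B_{w',l'}$ up to $O(1)$ possibilities.
\end{itemize}
Define
\begin{gather*}
\Phi(w,l)=H(x\mid B_{w,l}),\qquad\Lambda(w,l)=\sum_{w\le l'<l}\MI(x;\bth_{l'+\eta-w}\mid B_{w,l'}),\\
\Psi=\Phi+\Lambda,\qquad E(w)=\sum_{a<w}\eta e_a+\frac1J\Lambda(w,2w).
\end{gather*}
By $(*)$, the pairs $(Q_l,B_{w,l+\eta})$ and $(\bth_{l+\eta-w},B_{w,l})$ carry the same information. So the chain rule gives
\begin{equation}\label{vertical}
\Psi(w,l+\eta)-\Psi(w,l)=H(Q_l\mid B_{w,l+\eta}),
\end{equation}
and this is nondecreasing in $w$ by $(*)$. Since $\Psi(w,w)=H(x\mid Q_w)$, it follows that $\Psi$ is nondecreasing in both variables.

Next, $\MI(x;\bth_{a+\eta}\mid B_{w,w+a})=H(\bth_{a+\eta}\mid B_{w,w+a})-J\eta s_a$. So $\Lambda(w,w+a)$ is nondecreasing in $w$ and in $a$. Also $\Lambda(1,2)=\MI(x;\bth_1)$. Finally,
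\begin{align*}
\Psi(w+\eta,2w)-\Psi(w,2w)&=H(\bu_{w,2w}\mid B_{w+\eta,2w},\bth_w)\\
&\qquad+\Lambda(w+\eta,2w+\eta)-\Lambda(w,2w)\\
&\le J(E(w+\eta)-E(w)),
\end{align*}
because the entropy term is at most $J\log N_w$. By the monotonicity of \eqref{vertical}, the same bound holds with $2w$ replaced by any $l\le2w$.

Extend these functions to real parameters by rounding. The functions $\Phi$ and $S$ are Lipschitz, $\Psi$ is Lipschitz in $l$, and $\Psi$ and $E$ are monotone. By Helly's theorem we may pass to pointwise limits, which we denote by the same letters. For $w\ge1$ we set $\Psi=F_\infty$, $E=E(1)$ and $S'=1$. Functions which are monotone in each variable are differentiable almost everywhere \cite{CC}. Put
\[
s=S',\qquad P=\partial_w\Psi,\qquad V=\partial_l\Psi.
\]

\begin{proposition}\label{profile}
On the region $w\le l\le2w$ the following hold.

\textup{(a)} $\Psi$ is nondecreasing in both variables, and $\Psi(w,l)\le\alpha l$. For $l'>l$, the difference $\Psi(w,l')-\Psi(w,l)$ is nondecreasing in $w$.

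\textup{(b)} $\Psi(w,l)-JE(w)$ is nonincreasing in $w$. The function $E$ is nondecreasing, with $E(0)=0$, $E(1)\le E_\infty$ and $E'\ge1-s$. Also $S(a)\ge\epsilon a$.

\textup{(c)} Almost everywhere $V\le1$, and
\[
P\ge J\min(1,V+s(l-w))\quad\text{if }V>0\text{ and }s(l-w)>0.
\]
\end{proposition}

Parts (a) and (b) follow from the above, together with \eqref{tree} and \eqref{budget}. We now prove (c).

\subsection*{\it The Furstenberg estimate}
A dyadic $\delta$-tube is the union of the lines whose slope and intercept lie in a dyadic $\delta$-square; slopes lie in $[-1,1)$. A family of dyadic $\delta$-cubes is a \emph{$(\delta,t,C)$-set} if each dyadic cube of side $r\ge\delta$ contains a proportion at most $Cr^t$ of it.

\begin{theorem}[{\cite[Theorem 4.1]{RW}}]\label{rw}
Let $0<s\le1$, $0<t\le2$, $\epsilon'>0$ and $\phi(t)=\min(t,\frac{s+t}2,1)$. There is $\kappa>0$ such that the following holds for small $\delta$. Let $\mathcal P$ be a $(\delta,t,\delta^{-\kappa})$-set of squares in the unit square. Suppose that each $p\in\mathcal P$ meets every tube of a family $\mathcal T(p)$ of $\sim M$ dyadic $\delta$-tubes, whose slopes form a $(\delta,s,\delta^{-\kappa})$-set. Then $\#\bigcup_p\mathcal T(p)\ge\delta^{\epsilon'-\phi(t)}M$.
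\end{theorem}

\begin{lemma}\label{furst}
Let $p=(u,y)\in\R^2$ and $\xi\in[0,1)$ be bounded random variables depending on $\delta\to0$. Let $p_z$, $\xi_z$, $\ell_z$ be the dyadic cubes of side $\delta^z$ containing $p$, $\xi$ and $(\xi,u+\xi y)$, respectively. Here $z$ runs over a grid which becomes dense in $[0,1]$. Suppose that all joint distributions of these variables are uniform on their supports up to factors $\delta^{o(1)}$. Take entropies to base $1/\delta$, and suppose that for some $s,v>0$,
\[
H(\xi_z\mid p_1)\ge sz-o(1),\qquad H(p_z\mid\ell_1)\ge vz-o(1).
\]
Then $\MI(p_1;\ell_1)\ge\min(1,s+v)-o(1)$.
\end{lemma}

\begin{proof}
We may assume that $H(p_z)\to g(z)$. Put $t=\inf_{z>0}g(z)/z\in[v,2]$. By uniformity, for each fixed $z>0$ the squares $p_z$ and the tubes $\ell_z$ satisfy the hypotheses of Theorem \ref{rw} at scale $\delta^z$. Thus
\[
\MI(p_z;\ell_z)=H(\ell_z)-H(\ell_z\mid p_z)\ge\phi(t)z-o(1).
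\]
It follows that $vz\le H(p_z\mid\ell_z)+o(1)\le g(z)-\phi(t)z+o(1)$. Hence $t-\phi(t)\ge v>0$, which forces $\phi(t)\ge\min(1,s+v)$. Now take $z=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{profile}(c)]
Since $V=0$ for $l>1$, we may assume $l<1$ and $0<a:=l-w<w$. We may also assume that $\Psi$ and $\Lambda$ are differentiable at $(w,l)$, and $S$ at $a$. Let $c\to0$ so slowly along our sequence that $\eta$ and all errors of convergence are $o(c)$. Put
\[
B=B_{w+c,l+c},\qquad B'=B_{w,l},\qquad T^j=(\theta^j_{a+c},u^j_{w,l+c}).
\]
Then $(B,T^1,\dots,T^J)$ carries the same information as $B_{w,l+c}$.

For $l'\ge l$, the variable $B_{w-c,l'+\eta}$ determines $B_{w,l+c}$ by $(*)$, provided $l'<l+c$. So \eqref{vertical} gives, for $0\le z\le c$,
\begin{equation}\label{shading}
\begin{aligned}
H(Q_{l+c-z}\mid B_{w,l+c})&\ge\Psi(w-c,l+c)-\Psi(w-c,l+c-z)\\
&=Vz+o(c).
\end{aligned}
\end{equation}
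By \eqref{hermite} the left side is at most $z+O(\eta)$. Hence $V\le1$.

Next, let $a\le a'<a+c$. By $(*)$, the pair $(\bth_{a'},B)$ determines $B_{w+c,w+c+a'}$, while $B_{w-c,w-c+a'}$ determines $(\bth_{a'},B')$. Expanding $H(\bth_{a+c}\mid B)-H(\bth_{a+c}\mid B')$ by the chain rule, we get
\begin{equation}\label{indep}
\begin{aligned}
\MI(B';\bth_{a+c}\mid B)&\le\Lambda(w+c,l+2c)-\Lambda(w+c,l+c)\\
&\quad-\Lambda(w-c,l)+\Lambda(w-c,l-c)=o(c).
\end{aligned}
\end{equation}

Now let $V>0$ and $s(a)>0$, and fix $j$. If $J=2$, let $j'$ be the other index; if $J=1$, omit the variables with index $j'$. Condition on $(B,T^{j'})$. Let $x_B$ be a point of the tube $B$, and let $t_0$ and $t$ be the left endpoints of $\theta^j_a$ and $\theta^j_{a+c}$. Put $\delta=R^{-c}$ and
\[
u=\frac{(x-x_B)\cdot\gamma'(t_0)}{R^{w+c}},\qquad y=\frac{(x-x_B)\cdot\gamma''(t_0)}{R^{l+c}},\qquad\xi=R^a(t-t_0).
\]
These are bounded, and $R^{-w-c}(x-x_B)\cdot\gamma'(t)=u+\xi y+O(\delta)$. So $\ell_1$ carries the same information as $T^j$, and $B'$ determines $p_1$ up to $O(1)$ possibilities.

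The first entropy hypothesis of Lemma \ref{furst} holds with exponent $s(a)$, by \eqref{branch}. The second holds with exponent $V$, by \eqref{shading}. Indeed, by \eqref{hermite}, $B_{w,l+c}$ and $p_z$ determine $Q_{l+c-zc}$ up to $R^{O(\eta)}$ possibilities. So, with $m=\min(1,V+s(a))$,
\begin{align*}
mc-o(c)&\le\MI(B';T^j\mid B,T^{j'})\\
&\le\MI(B';\bth_{a+c}\mid B)+H(u^j_{w,l+c}\mid B,\bth_{a+c},u^{j'}_{w,l+c}).
\end{align*}
Summing over $j$ and using \eqref{indep}, we get $H(\bu_{w,l+c}\mid B,\bth_{a+c})\ge Jmc-o(c)$. With \eqref{shading} this gives
\[
(Jm+V)c-o(c)\le H(B'\mid B)=\Phi(w+c,l+c)-\Phi(w,l).
\]
Since $\Lambda(w+c,l+c)\ge\Lambda(w,l)$, the right side is at most $(P+V)c+o(c)$.
\end{proof}

\subsection*{\it Sumsets of scales}
It remains to show that Proposition \ref{profile} contradicts \eqref{contra}. We use the following lemma, which is proved in Appendix B.

\begin{lemma}\label{mann}
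Let $g_1,g_2:[0,c]\to[0,1]$ and $g:[0,c]\to[0,\infty)$ be measurable. Suppose that $\int_0^zg_i\ge\rho_iz$ for all $z\le c$, where $\rho_1,\rho_2>0$. Suppose also that
\[
g(z_1+z_2)\ge\min(1,g_1(z_1)+g_2(z_2))
\]
for almost all $(z_1,z_2)$ with $z_1+z_2\le c$ and $g_1(z_1)g_2(z_2)>0$. Then $\int_0^cg\ge\min(1,\rho_1+\rho_2)c$.
\end{lemma}

Let $e=\min(1,E')$ and $\widetilde E(w)=\int_0^we\le E(w)$. For $0\le r<1$, let $\sigma(r)$ be the smallest maximizer of $\widetilde E(w)-(1-r)w$. Then $\sigma(r)$ is nondecreasing and $\sigma(0)=0$. The maximum value is
\[
W_r=\int_0^r\sigma(r')\,dr',\qquad\text{and}\qquad W_1=\widetilde E(\infty)\le E_\infty.
\]
By maximality,
\begin{equation}\label{schn}
\int_{\sigma(r)}^{\sigma(r)+z}(1-e)\ge rz,\qquad z\ge0.
\end{equation}

Put $\rho=(2-\alpha)/3$ if $d=2$, and $\rho=1/(\alpha+1)$ if $d=3$. Thus $0<\rho<1/2$. Let $\sigma=\sigma(\rho)$ and $w(l)=\max(\sigma,l/2)$, and define
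\[
G(l)=\Psi(w(l),l)-JE(w(l)),\qquad U(r)=\sup_{l\ge\sigma}\,(G(l)-(1-r)l).
\]
The function $U$ is convex and continuous on $[0,1]$; we write $U'$ for its left derivative. Since $F_\infty\le U(1)+JE_\infty$, it suffices to prove
\begin{equation}\label{goal}
U(1)\le(q_0/2-J)W_1.
\end{equation}

\begin{lemma}\label{subadd}
Let $r_1,r_2\ge0$, $\max(r_1,r_2)\ge\rho$ and $r=r_1+r_2<1$. Then the supremum defining $U(r)$ may be restricted to $l\le\sigma(r_1)+\sigma(r_2)$. Consequently $U'(r)\le\sigma(r_1)+\sigma(r_2)$.
\end{lemma}

\begin{proof}
Let $v(l)$ be the essential infimum of $V(w,l)$ over $w(l)<w<l$. By (a), it is the limit as $w\downarrow w(l)$. By (b),
\[
G(l')-G(l)\le\Psi(w(l'),l')-\Psi(w(l'),l)\qquad\text{if }w(l')\le l\le l'.
\]
Taking fine partitions, we get $G(l')-G(l)\le\int_l^{l'}v$ for all $l'\ge l\ge\sigma$.

Let $\bar s=s$ on $[0,\sigma]$ and $\bar s=1-e$ on $(\sigma,\infty)$, so that $1-e\le\bar s\le s$. Consider $(w,a)$ with $w>\max(\sigma,a)$ and $\bar s(w)\bar s(a)>0$. By (b), $P(w,w+a)\le Je(w)<J$ almost everywhere. So (c) gives $V(w,w+a)\le(e(w)-s(a))_+$, and hence
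\[
1-v(w+a)\ge\min(1,\bar s(w)+\bar s(a)).
\]
By symmetry, this holds for almost all $(w,a)$ with $\max(w,a)>\sigma$ and $\bar s(w)\bar s(a)>0$.

Put $l_0=\sigma(r_1)+\sigma(r_2)$. Apply Lemma \ref{mann} with $g_i=\bar s(\sigma(r_i)+\cdot)$ and $g=1-v(l_0+\cdot)$. By \eqref{schn} we may take $\rho_i=r_i$ if $r_i>0$. If $r_i=0$ we may take $\rho_i=\min(\epsilon,\rho)$, since $S(a)\ge\epsilon a$. We obtain $G(l)-G(l_0)\le(1-r)(l-l_0)$ for $l\ge l_0$.
\end{proof}

Integrating along the segment from $(r_1,r_2)=(\rho,\rho)$ to $(1,0)$ gives
\begin{equation}\label{segment}
U(1)\le U(2\rho)+\frac{1-2\rho}{1-\rho}(W_1-W_\rho)+\frac{1-2\rho}\rho W_\rho.
\end{equation}

\subsection*{\it The case $d=3$}
Lemma \ref{subadd} with $(r_1,r_2)=(\rho,0)$, together with $\widetilde E(\sigma)=(1-\rho)\sigma+W_\rho$, gives
\[
U(\rho)=G(\sigma)-(1-\rho)\sigma\le(\alpha-3+3\rho)\sigma-2W_\rho.
\]
The segment from $(\rho,0)$ to $(\rho,\rho)$ then gives
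\[
U(2\rho)\le U(\rho)+\rho\sigma+W_\rho\le\frac{(\alpha-1)^2}{\alpha+1}\sigma-W_\rho.
\]
Since $(1-\rho)\sigma\le W_1-W_\rho$, \eqref{segment} yields
\[
U(1)\le\Big(\frac{(\alpha-1)^2}\alpha+\frac{\alpha-1}\alpha\Big)(W_1-W_\rho)+(\alpha-2)W_\rho\le(\alpha-1)W_1.
\]
This is \eqref{goal}, as $q_0=2\alpha+2$.

\subsection*{\it The case $d=2$}
Here we need a better bound for $U(2\rho)$.

\begin{lemma}\label{tube}
For $0\le a\le w$ we have $\Psi(w,w+a)\le\alpha w+(1-2\rho)a+W_\rho/2$.
\end{lemma}

\begin{proof}
We may replace $\Psi$ by its right limit in $w$, which is upper semicontinuous and still satisfies (a) and (c). For $0\le r\le\rho$ put $v=(\alpha-r)/2>0$ and
\[
Z(r)=\max_{0\le a\le w}\big(\Psi(w,w+a)-\alpha w-va\big).
\]
We claim that there is a maximizer with $a\le\sigma(r)$. Let $(w,a)$ be a maximizer with $c=a-\sigma(r)>0$, and put $l=w+a$. By maximality, $g_1(z)=V(w,l-z)$ satisfies $\int_0^zg_1\ge vz$ for $z\le c$. Let $g_2=s(\sigma(r)+\cdot)$. It satisfies the hypothesis of Lemma \ref{mann} with $\rho_2=r$, or with $\rho_2=\epsilon$ if $r=0$.

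Put $w'=w+c-z_1-z_2$ and $l'=l-z_1$. By (a) and (c), almost everywhere on the set where $g_1(z_1)g_2(z_2)>0$ we have
\[
P(w',l)\ge P(w',l')\ge\min(1,V(w',l')+s(l'-w'))\ge\min(1,g_1(z_1)+g_2(z_2)).
\]
Since $v+r\le1$, Lemma \ref{mann} gives $\Psi(w+c,l)-\Psi(w,l)\ge(v+r)c$. As $2v+r=\alpha$, the pair $(w+c,\sigma(r))$ is also a maximizer. This proves the claim.

It follows that $Z(0)\le0$, and that the left derivative of the convex function $Z$ is at most $\sigma(r)/2$. So $Z(\rho)\le W_\rho/2$. Finally, $(\alpha-\rho)/2=1-2\rho$.
\end{proof}

By Lemma \ref{subadd}, $U(2\rho)$ is a supremum over $\sigma\le l\le2\sigma$, where $w(l)=\sigma$. So Lemma \ref{tube} gives
\[
U(2\rho)\le(\alpha-1+2\rho)\sigma+W_\rho/2-\widetilde E(\sigma)=-W_\rho/2.
\]

If $\alpha\le1$, then $\rho\ge1/3$, and hence $\frac{1-2\rho}\rho-\frac12\le\frac{1-2\rho}{1-\rho}$. So \eqref{segment} gives $U(1)\le\frac{1-2\rho}{1-\rho}W_1$. This is \eqref{goal} with $q_0=6\alpha/(1+\alpha)$.

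If $\alpha>1$, put $b=3\rho=2-\alpha$. The segment from $(\rho,\rho)$ to $(b,0)$ gives $U(b)\le W_b/2$. The segments from $(b,0)$ to $(1,0)$ and from $(0,b)$ to $(1,0)$ then give, respectively,
\[
U(1)\le W_1-\tfrac12W_b,\qquad U(1)\le(1-b)W_1+\big(\tfrac1b-\tfrac12\big)W_b.
\]
Averaging with weights $1-b/2$ and $b/2$, we obtain $U(1)\le(1-b^2/2)W_1$. This is \eqref{goal} with $q_0=\alpha(4-\alpha)$. The proof of Proposition \ref{broad} is complete.

\appendix

\section{Necessary conditions for the estimate \eqref{frac}}

We may assume $\gamma\in\mathfrak G$ and $\lambda=1$. We ignore constant factors in the condition $\mu\in\fB$. A finite sum of compactly supported members of $\fB$ is in $\fB$ if they are first translated far enough apart.

\subsection*{\it The conditions $\beta/q+1/p\le1$ and $q\ge\beta+1$}
Let $v_1(t),\dots,v_d(t)$ be the basis dual to $\gamma'(t),\dots,\gamma^{(d)}(t)$, and let $d-j-1<\alpha\le d-j$. Following \cite[Appendix A]{HL}, let $\mu_{t,\delta}\in\fB$ be the measure $|y_{j+1}|^{\alpha-d+j}dy_{j+1}\cdots dy_d$ on the set
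\[
\Big\{\sum_{k>j}y_kv_k(t):|y_k|\le c\delta^{-k}\Big\}.
\]
Its mass is $\sim\delta^{-\beta}$, and $|T\chi_{[t,t+\delta]}|\gtrsim\delta$ on its support. This gives $\beta/q+1/p\le1$.

Next let $f=\sum_{|\theta|=\delta}e^{-ix_\theta\cdot\gamma}\chi_\theta$ and $\mu=\sum\mu_{t_\theta,\delta}(\cdot-x_\theta)$, with the $x_\theta$ far apart. By Lemma \ref{kernel}, $|Tf|\gtrsim\delta$ on the support of $\mu$. So $\delta^{q-\beta-1}\lesssim1$, and $q\ge\beta+1$.

\subsection*{\it The conditions $1/q+1/p\le1$ and $q\ge2$}
Let $x_k=(kD,0,\dots,0)$ for $1\le k\le n$, with $D$ very large. Let $\mu$ be Lebesgue measure on $\bigcup B(x_k,c)$. The set $F=\{t:\operatorname{dist}(D\gamma_1(t),2\pi\Z)\le c/n\}$ has measure $\sim1/n$, and $|T\chi_F|\gtrsim1/n$ on these balls. So $1/q+1/p\le1$.

With the Rudin--Shapiro signs, $f=n^{-1/2}\sum\pm e^{-ix_k\cdot\gamma}$ is bounded, and $|Tf|\gtrsim n^{-1/2}$ on the balls. So $q\ge2$.

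\subsection*{\it Failure at $q=\beta+1$ when $\alpha\ge2$}
For small dyadic $\delta$, let $\mu_\delta$ be the sum of the measures $\mu_{t,\delta}(\cdot-\delta^{-d}v_d(t))$ over $t\in\delta\Z\cap[1/4,3/4]$. If $x$ and $x'$ lie in the pieces indexed by $t\ne t'$, then $|(x-x')\cdot\gamma^{(d-1)}(t')|\gtrsim\delta^{-d}|t-t'|$. So a ball of radius $r$ meets $O(1+r\delta^{d-1})$ pieces. For $r\ge\delta^{1-d}$ each of them contributes $O(r\delta^{d-\beta})$.

Since $\alpha\ge2$ and $\beta\le(d-1)\alpha+1$, it follows that $\mu_\delta\in\fB$. As $\mu_\delta$ is supported where $|x|\sim\delta^{-d}$, any finite sum $\mu$ of these measures is also in $\fB$.

On the piece indexed by $t$, substitute $t+\delta s$ in the integral $T1(x)$. Up to an additive constant, the phase is within $O_A(c+\delta)$ of $s^d/d!$ for $|s|\le A$. By van der Corput's lemma, the range $|s|>A$ contributes $O(\delta/A)$. Since $\int_\R e^{is^d/d!}ds\ne0$, we get $|T1|\gtrsim\delta$ for large $A$ and small $c,\delta$. Each scale therefore contributes $\gtrsim1$ to $\int|T1|^{\beta+1}d\mu$, and \eqref{frac} fails even for $p=\infty$.

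\subsection*{\it The parabola}
We adapt the lattice example of \cite{BBCRV}, which is also used in \cite{ZZ}, so that $f$ is bounded. Let $1/2<\alpha<2$ and $e(x)=e^{2\pi ix}$. After a dilation, $Tf(y,s)=\int e(yt+st^2/2)f(t)\,dt$. Let $N$ be a large integer, $R^{2-\alpha}=N^3$ and $D=R/(20N)$. Put
\[
f(t)=N^{-1/2}\chi(t)\sum_{k=1}^Ne(k^2/N-kDt),
\]
where $\chi\in C_c^\infty(0,1)$ equals $1$ on $[1/4,3/4]$. By van der Corput's second derivative test, $\|f\|_\infty\lesssim1$. In the region $R\le s\le2R$, $-0.6\le y/s\le-0.4$, stationary phase gives
\[
|Tf(y,s)|=(Ns)^{-1/2}\Big|\sum_{k=1}^Ne\Big(k\frac{Dy}s-k^2\Big(\frac{D^2}{2s}-\frac1N\Big)\Big)\Big|+O(R^{-1}).
\]

The map $(y,s)\mapsto(NDy/s,\ N^2D^2/(2s)-N)$ is bi-Lipschitz on this region. Let $X$ be the preimage of $N\Z\times N^2\Z$. Then $\#X\sim R^\alpha$, and a ball of radius $r\in[1,R]$ contains $\lesssim(1+r/N)(1+r/N^2)\lesssim r^\alpha$ of its points. So Lebesgue measure on a small neighborhood of $X$ is in $\fB$. On that neighborhood, $|Tf|\gtrsim(N/R)^{1/2}=R^{-(1+\alpha)/6}$. Hence $q\ge6\alpha/(1+\alpha)$.

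\section{Proof of Lemma \ref{mann}}

Mann's theorem \cite{M} states the following. Let $A_1,A_2$ be sets of nonnegative integers containing $0$, with $\#(A_i\cap[1,m])\ge\rho_im$ for $1\le m\le n$. Then $\#((A_1+A_2)\cap[1,n])\ge\min(1,\rho_1+\rho_2)n$.

We may take $c=1$. Let $\kappa>0$ be small, and let $M$ and then $N$ be large integers. Put $I_k=[k/N,(k+1)/N)$. Let $n_{i,k}$ be the largest integer $n\le M$ such that $g_i\ge n/M$ on a subset of $I_k$ of relative measure at least $1-\kappa$. Put
\[
A_i=\{kM+m:0\le k<N,\ 0\le m<n_{i,k}\}.
\]
By the Lebesgue differentiation theorem, $\#(A_i\cap[0,m))\ge\rho_im-\kappa^2MN$ for all $m\le MN$.

Let $m_i\in[0,MN]$ minimize $\#(A_i\cap[0,m))-(\rho_i-\kappa)m$. Then $m_i\le\kappa MN$, and $A_i-m_i$ has at least $(\rho_i-\kappa)m$ elements in $[0,m)$ for $m\le MN-m_i$. Apply Mann's theorem to the sets $((A_i-m_i)\cap[0,\infty))+\{0,1\}$. We get
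\[
\#\big((A_1+A_2+\{0,1,2\})\cap[0,MN]\big)\ge\min(1,\rho_1+\rho_2-2\kappa)(1-2\kappa)MN-1.
\]

On the other hand, suppose that $n_{1,k_1}n_{2,k_2}>0$ and that $k<N$ is $k_1+k_2$ or $k_1+k_2+1$. By Fubini's theorem, $g\ge\min(1,(n_{1,k_1}+n_{2,k_2})/M)$ on a subset of $I_k$ of relative measure at least $1-2\kappa$. The set $A_1+A_2$ meets $[kM,(k+1)M)$ in an initial segment. Its length is at most the largest value of $\min(M,n_{1,k_1}+n_{2,k_2})$ over these pairs, and hence at most $(1-2\kappa)^{-1}MN\int_{I_k}g$. Adding $\{0,1,2\}$ creates only $O(N)$ further elements. Sum over $k$, divide by $MN$, and let $M\to\infty$ and $\kappa\to0$. \qed

\end{document}
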